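\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title{Smale's fifth problem for curves of bounded genus}
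\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an unconditional algorithm that decides whether a polynomial equation $f(x,y)=0$ has an integer solution, and lists the solutions when they are finite in number. On curves of bounded genus and arbitrary degree it runs in exponential time, with an exponent independent of the genus. This answers Smale's fifth problem for such curves. In general it runs in doubly exponential time. The proof combines an effective height bound, which requires no knowledge of the Mordell--Weil group, with lattice reduction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f=\sum a_{ij}X^iY^j\in\Z[X,Y]$ have degree $d\geq1$. By Siegel's theorem \cite{Sie}, a component of the curve $f=0$ has finitely many integer points if it has positive genus or at least three places at infinity. Siegel's proof gives no way of finding these points, or of deciding whether there is one. The affine Chabauty method of Leonhardt and L\"udtke \cite{LL} confines them to a finite set of $p$-adic points, provided that the Mordell--Weil rank is small enough.

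In this paper we find the integer points with no hypothesis on the rank, and we estimate the cost of doing so. The benchmark is the fifth problem in Smale's list \cite{Sma}. Define the \emph{size} of $f$ by
\[
s=\sum_{i+j\leq d}\max(1,\log|a_{ij}|).
\]
Smale asks whether the solubility of $f=0$ in integers can be decided in time $2^{s^c}$ for a universal constant $c$.

\subsection{Main results}

We use the following terminology:
\begin{itemize}
\item a \emph{component} is an irreducible component of $f=0$ over $\Qbar$;
\item its \emph{genus} is the genus of its smooth projective model;
\item its \emph{cusps} are the points of this model where $x$ or $y$ has a pole;
\item \emph{time} means deterministic bit complexity.
\end{itemize}

\begin{thmABC}\label{thm:main}
There are an absolute constant $c$ and an algorithm with the following property. The input is a non-constant $f\in\Z[X,Y]$ of size $s$, and an integer $g\geq0$ such that every component with at most two cusps has genus at most $g$. In time
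\[
2^{(2^{g^3}s)^c}
\]
the algorithm outputs a set of integer solutions of $f=0$. This set is non-empty if a solution exists, and it contains all solutions if there are finitely many. It always contains every solution lying on a component of positive genus or with at least three cusps.
\end{thmABC}

We have $(2^{g^3}s)^c\leq 2^{2cg^3}+s^{2c}$, and $g=(d-1)(d-2)/2\leq s$ is always a valid choice. This gives the following consequences.

\begin{thmABC}\label{thm:smale}
\leavevmode
\begin{enumerate}
\item For curves whose components have genus at most $g$, solubility in integers can be decided in time $C(g)\,2^{s^{2c}}$, where $C(g)$ depends only on $g$.
\item Hilbert's tenth problem in two unknowns is decidable in time $2^{2^{O(s^3)}}$.
\end{enumerate}
\end{thmABC}

The arithmetic input is a height bound for curves with three cusps over number fields. We write $h$ for the absolute logarithmic affine height of a tuple or polynomial, $\Delta_K$ for the discriminant of $K$, and $\|\alpha\|$ for the largest absolute value of a conjugate of $\alpha$.

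\begin{defn}\label{def:adm}
An \emph{admissible equation} is a pair $(K,F)$, consisting of a number field $K$ and an absolutely irreducible $F\in\cO_K[Z,W]$, monic in $W$, such that:
\begin{enumerate}
\item the function $z$ has at least three distinct poles on the smooth projective model of $F(z,w)=0$ over $\Qbar$;
\item each pole has a formal local parameter $t$ with $z=t^{-e}$ and $w\in K(\!(t)\!)$.
\end{enumerate}
It has \emph{size at most $B$} if $[K:\Q]$, $\log|\Delta_K|$, $\deg F$ and $h(F)$ are at most $B$.
\end{defn}

\begin{thmABC}\label{thm:height}
There is an absolute, effectively computable constant $c$ with the following property. If $(K,F)$ is an admissible equation of size at most $B$, then every solution $(z_0,w_0)\in\cO_K^2$ of $F=0$ satisfies
\[
\log\|z_0\|\leq 2^{B^c}.
\]
\end{thmABC}

\begin{rem}\label{rem:history}
Effective height bounds were known for the following classes of curves.
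\begin{enumerate}
\item Runge's method \cite{Run} applies when the cusps form enough Galois orbits.
\item Baker's method covers genus zero and genus one \cite{BC}. More generally, by Bilu \cite{Bil}, it covers curves having an \'etale cover with two multiplicatively independent units modulo constants. Corvaja, Lombardo and Zannier \cite{CLZ} apply this criterion to certain once-punctured curves of genus two.
\item If generators of the Mordell--Weil group are given, linear forms in abelian logarithms bound the integral points \cite{HK}. Harrison \cite{Har} obtains bounds for twice-punctured curves from the generalised Jacobian, again in terms of generators.
\end{enumerate}
As for complexity, Lagarias \cite{Lag} showed that solubility in degree two is in NP. We know of no published proof of decidability for all $f$.
\end{rem}

\begin{rem}\label{rem:credit}
The proofs draw on several earlier ideas. The functions in Proposition~\ref{prop:runge} come from Runge's construction. Writing a unit as a high power times a small factor, and then applying the Thue--Siegel principle, is Bombieri's approach to effective approximation on $\mathbb G_m$ \cite{Bom}; see also \cite{BBu}. The Wronskian argument goes back to Thue and Siegel. The filtered space of functions in Section~\ref{sec:search} is the one that Corvaja and Zannier \cite{CZ} use to deduce Siegel's theorem from the Subspace Theorem. The additional observation behind Theorem~\ref{thm:height} is that Bombieri's approach does not require units on the curve.
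\end{rem}

\begin{rem}\label{rem:limits}
Theorem~\ref{thm:main} falls short of a complete answer to Smale's problem. It gives singly exponential time unless some component has at most two cusps and genus larger than $(\log_2s)^{1/3}$. For curves with one or two cusps we pass to an \'etale cover, and our bound for the degree of its field of definition grows exponentially with a power of the genus.

Smale also proposes a height bound hypothesis: a soluble curve of positive genus should have a solution with $s^{O(1)}$ digits. We neither prove nor use it. Our bounds allow exponentially many digits, which is why an exhaustive search does not suffice.
\end{rem}

\subsection{Strategy}

Let $P$ be an integral point of large height $\Lambda$ on a curve with cusps $Q_1,Q_2,Q_3$. Its image in the generalised Jacobian has an abelian part and a toric part, as in \cite{LL}. We cannot control the abelian part, but the toric part is governed by units, and these can be approximated by high powers.

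Concretely, for each $\nu\geq1$ there is a function $\varphi_\nu$ whose divisor differs from $\nu(Q_2-Q_1)$ by boundedly many points. We find a unit $\xi$ of bounded height and a large integer $r$ such that the algebraic integers $\varphi_\nu(P)\xi^{-r\nu}$ have height $O(\Lambda)$ for a long range of $\nu$. At one archimedean place $P$ is very close to $Q_3$, and we arrange that $\xi$ is close to $1$ there. At this place the vector $(\varphi_\nu(P))_\nu$ is very close to a subspace of small dimension, spanned by the first Laurent coefficients at $Q_3$. An auxiliary Laurent polynomial that vanishes to high order at $1$ is then forced to vanish to high order at $\xi$. A Wronskian shows that this is impossible for large $\Lambda$.

For the algorithm, we record at each archimedean place the cusp that $P$ is near, and the rounded logarithm of its distance to that cusp. These data play the role of a reduction type. By the height bound they occupy polynomially many bits. From them, lattice reduction produces a non-zero function vanishing at $P$. Finally we try all possible data.

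\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects standard estimates. Section~\ref{sec:local} studies an integral point near the cusps, and Section~\ref{sec:global} proves Theorem~\ref{thm:height}. Section~\ref{sec:search} shows how to recover a point from its position relative to the cusps. In Section~\ref{sec:plane} we pass from plane curves to admissible equations, treat the remaining rational curves, and prove Theorem~\ref{thm:main}.

\section{Preliminaries on heights}\label{sec:prelim}

For real numbers $A_i\geq1$, the symbol $\poly(A_1,\dots,A_j)$ denotes a quantity bounded by $(2A_1\cdots A_j)^C$. Here $C$ is an absolute, effectively computable constant that may change from one occurrence to the next. Constants implied by $O(\cdot)$ are also absolute.

\subsection{Linear algebra}\label{ss:linear}

Suppose that a subspace of $\Qbar^N$ is cut out by at most $N'$ linear equations whose coefficients have height at most $B$. By Cramer's rule, its reduced echelon basis has height $\poly(B,N,N')$. This basis is defined over every number field $K$ whose absolute Galois group preserves the subspace. If $[K:\Q]\leq B$, we can multiply it by a positive integer so that its entries $\alpha$ lie in $\cO_K$ and satisfy $\|\alpha\|\leq2^{\poly(B,N,N')}$.

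Similarly, resultants and characteristic polynomials in a bounded number of variables have degree and height polynomial in those of the data.

\subsection{Number fields}\label{ss:fields}

If $K=\Q(\alpha_1,\dots,\alpha_j)$ has degree $D$, then \cite[Theorem~2]{Sil} gives
\begin{equation}\label{eq:silverman}
\log|\Delta_K|\leq 2D^2h(\alpha_1,\dots,\alpha_j)+D\log D.
\end{equation}

Suppose that $D$ and $\log|\Delta_K|$ are at most $B$. Then the regulator satisfies $R_K\leq2^{\poly(B)}$ \cite[Theorem~6.5]{Len}. By Minkowski's second theorem, $\cO_K$ has a $\Z$-basis $(\omega_i)$ with $\|\omega_i\|\leq2^{\poly(B)}$. The coordinates of $\alpha\in\cO_K$ in this basis are at most $2^{\poly(B)}\|\alpha\|$ in absolute value.

Siegel's lemma over $\Z$ therefore implies the following. A system of $E$ homogeneous linear equations in $U>E$ unknowns, with coefficients $\alpha\in\cO_K$ satisfying $\|\alpha\|\leq A$ for some $A\geq1$, has a non-zero solution $(x_i)$ in $\cO_K$ with
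\begin{equation}\label{eq:siegel}
\|x_i\|\leq 2^{\poly(B)}\bigl(2^{\poly(B)}UA\bigr)^{E/(U-E)}.
\end{equation}

\subsection{Eisenstein's theorem}

\begin{lemma}\label{lem:eis}
Let $G\in K[X,Y]$ be monic and separable in $Y$, and suppose that $[K:\Q]$, $\deg G$ and $h(G)$ are at most $B$. Let $\eta=\sum_{l\geq0}a_lt^l\in\Qbar[\![t]\!]$ satisfy $G(t^e,\eta)=0$, where $1\leq e\leq B$.
\begin{enumerate}
\item There is a positive integer $q\leq2^{\poly(B)}$ such that, for all $l$, the number $q^{l+1}a_l$ is an algebraic integer and $\|a_l\|\leq q^{l+1}$.
\item The $a_l$ generate an extension of $K$ of degree at most $\deg_YG$. It is generated by those with $l\leq\poly(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the quantitative Eisenstein theorem of Bilu and Borichev \cite{BBo}, as recalled in \cite[\S4.1]{BSS}. That theorem gives $|a_l|_v\leq B_vA_v^{l/e}$, with $A_v,B_v\geq1$ and with the normalised sums of $\log A_v$ and $\log B_v$ bounded by $\poly(B)$. It also bounds by $\poly(B)$ the sum of $\log p$ over the primes $p$ at which some $a_l$ is not integral. Together these give $q$.

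For (2), the conjugates of $\eta$ over $K$ are roots of $G(t^e,Y)$. Two distinct roots differ in a coefficient whose index is at most the order of the discriminant at $t=0$.
\end{proof}

\section{Local theory: integral points near the cusps}\label{sec:local}

In Sections~\ref{sec:local}--\ref{sec:search} we fix an admissible equation $(K,F)$ of size at most $B$ and a solution $P=(z_0,w_0)\in\cO_K^2$. Put
\[
D=[K:\Q],\qquad m=\deg_WF,\qquad \kappa=\deg_ZF,\qquad k=\kappa m,\qquad b=mk+1.
\]
Let $Q_1,\dots,Q_n$ be the poles of $z$, which we also call cusps, and let $e_1,\dots,e_n$ be their orders. Thus $3\leq n\leq m=\sum e_i$. The letter $\sigma$ runs over the $D$ embeddings $K\to\C$.

\subsection{Expansions}

Write $z=t^{-e_i}$ and $w=t^{-e_i\kappa}\eta_i(t)$ at $Q_i$. The polynomial
\[
G(X,Y)=X^{\kappa m}F(1/X,Y/X^\kappa)
\]
is monic in $Y$, and $G(t^{e_i},\eta_i)=0$. Hence $\eta_i\in K[\![t]\!]$, and
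\begin{equation}\label{eq:factor}
G(X,Y)=\prod_{i=1}^n\ \prod_{\zeta^{e_i}=1}\bigl(Y-\eta_i(\zeta X^{1/e_i})\bigr).
\end{equation}
Fix an integer $q\leq2^{\poly(B)}$ for which Lemma~\ref{lem:eis}(1) holds for all the $\eta_i$.

Let $\cP_a$ be the $K$-span of the functions $z^uw^j$ with $0\leq u\leq a$ and $0\leq j<m$. It has dimension $m(a+1)$. We call $\varphi\in\cP_a$ \emph{integral} if its coefficients lie in $\cO_K$, and we write $\|\varphi\|$ for the maximum of $\|\alpha\|$ over its coefficients $\alpha$.

The coefficient of $t^l$ in $\eta_i^j$ is a sum of at most $2^{l+j}$ products of $j$ coefficients of $\eta_i$. So the expansion of an integral $\varphi\in\cP_a$ at $Q_i$ has the form
\begin{equation}\label{eq:expansion}
\begin{gathered}
\varphi=t^{-e_i(a+k)}\sum_{l\geq0}\gamma_lt^l,\\
q^{l+m}\gamma_l\in\cO_K,\qquad \|\gamma_l\|\leq m(a+1)\|\varphi\|(2q)^{l+m}.
\end{gathered}
\end{equation}

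\subsection{The position of a point}

Suppose that $|\sigma z_0|\geq(4q)^m$. After applying $\sigma$, the series in \eqref{eq:factor} converge at $X=1/\sigma z_0$. Hence there are an index $i=i(\sigma)$ and a number $\tau_\sigma\in\C$ with
\[
\sigma z_0=\tau_\sigma^{-e_i},\qquad \sigma w_0=\tau_\sigma^{-e_i\kappa}(\sigma\eta_i)(\tau_\sigma),\qquad |\tau_\sigma|\leq\frac1{4q}.
\]
We set $\lambda_\sigma=-\log|\tau_\sigma|$. If $|\sigma z_0|<(4q)^m$, we set $i(\sigma)=1$ and $\lambda_\sigma=0$. We make these choices so that $i(\sigma)$ and $\lambda_\sigma$ are invariant under complex conjugation. Put
\[
\Lambda_i=\sum_{i(\sigma)=i}\lambda_\sigma,\qquad \Lambda=\sum_\sigma\lambda_\sigma.
\]
Then
\begin{equation}\label{eq:house}
\log\|z_0\|\leq m\Lambda+\poly(B).
\end{equation}

\begin{lemma}\label{lem:estimate}
Let $\varphi\in\cP_a$ be non-zero and integral, with $\ord_{Q_i}\varphi\geq o_i$ for all $i$. Let $A\geq1$ be an upper bound for $a$, $\log\|\varphi\|$ and the $|o_i|$.
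\begin{enumerate}
\item For every $\sigma$ we have $\log|\sigma\varphi(P)|\leq-o_{i(\sigma)}\lambda_\sigma+\poly(B,A)$.
\item If $\varphi(P)=0$, then $\Lambda\leq\poly(B,A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda_\sigma>0$, evaluate \eqref{eq:expansion} at $\tau_\sigma$ and sum the resulting geometric series. If $\lambda_\sigma=0$, then $|\sigma z_0|$ and $|\sigma w_0|$ are at most $2^{\poly(B)}$, because $F$ is monic in $W$. This proves (1).

If $\varphi(P)=0$, then $z_0$ is a root of $\Res_W(F,\varphi)\in\cO_K[Z]$. This resultant is non-zero, because $F$ is irreducible and $\deg_W\varphi<m$. Its degree and height are $\poly(B,A)$. Hence $h(z_0)\leq\poly(B,A)$, which gives (2).
\end{proof}

\subsection{Runge functions}

\begin{prop}\label{prop:runge}
Let $i\neq j$ and $\nu\geq1$. Put $o_i=-\nu$, $o_j=\nu$, and $o_l=0$ for $l\neq i,j$. There is a non-zero integral $\varphi\in\cP_\nu$ with $\log\|\varphi\|\leq\poly(B,\nu)$ and
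\[
\ord_{Q_l}\varphi\geq o_l-e_lk\qquad(1\leq l\leq n).
\]
\end{prop}

\begin{proof}
By \eqref{eq:expansion}, the condition at $Q_l$ amounts to $e_l\nu+o_l\geq0$ linear equations over $K$, with coefficients of height $\poly(B,\nu)$. There are $m\nu$ equations in all, and $\dim\cP_\nu=m(\nu+1)$. Now apply \S\ref{ss:linear}.
\end{proof}

These functions show that a large integral point is spread almost equally among the cusps.

\begin{cor}\label{cor:balance}
There is an absolute constant $C$ such that, for $\nu\geq1$ and $\Lambda\geq(B\nu)^C$, we have
\[
|\Lambda_i-\Lambda_j|\leq b\Lambda/\nu\qquad\text{for all }i,j.
\]
If moreover $\nu\geq2mb$, then $\Lambda_i\geq\Lambda/(2m)$ for all $i$.
\end{cor}

\begin{proof}
Take $\varphi$ as in Proposition~\ref{prop:runge}. By Lemma~\ref{lem:estimate}(2), $\varphi(P)$ is a non-zero algebraic integer. Summing Lemma~\ref{lem:estimate}(1) over $\sigma$ gives
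\[
0\leq\nu(\Lambda_i-\Lambda_j)+mk\Lambda+\poly(B,\nu)\leq\nu(\Lambda_i-\Lambda_j)+b\Lambda.
\]
Exchanging $i$ and $j$ proves the first claim. The second follows because $\max_i\Lambda_i\geq\Lambda/m$.
\end{proof}

\section{Global theory: the height bound}\label{sec:global}

\subsection{Units in a prescribed direction}

\begin{lemma}\label{lem:unit}
Let $\sigma_0$ be an embedding and let $0<\delta\leq4^{-D-1}$. Put
\[
N_0=\lceil2\pi R_K(D/\delta)^D\rceil.
\]
Let $(y_\sigma)$ be a real vector with $y_{\bar\sigma}=y_\sigma$ and $\sum y_\sigma=0$. Then there are an integer $1\leq N\leq N_0$ and a unit $\xi\in\cO_K^\times$ such that
\[
\bigl|\log|\sigma\xi|-Ny_\sigma\bigr|\leq\delta\quad\text{for all }\sigma,\qquad |\arg\sigma_0\xi|\leq\delta.
\]
\end{lemma}

\begin{proof}
Let $\varepsilon_1,\dots,\varepsilon_u$ be fundamental units, so $u\leq D-1$. Write $\xi=\prod\varepsilon_j^{x_j}$. Consider the following $u+2$ linear forms in $(N,x_0,x_1,\dots,x_u)$:
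\[
N,\qquad \log|\sigma\xi|-Ny_\sigma,\qquad 2\pi x_0+\sum_{j=1}^ux_j\arg\sigma_0\varepsilon_j.
\]
Here $\sigma$ runs over representatives of all but one of the archimedean places. Their determinant is non-zero and at most $2\pi R_K$ in absolute value. By Minkowski's theorem, there is a non-zero integer vector with $|N|\leq N_0$ at which the other forms have absolute value at most $\delta/D$. The inequality at the omitted place follows by summing over all $\sigma$.

If $N=0$, then $|\sigma_0\xi-1|\leq4\delta$, and $|\sigma\xi-1|\leq3$ for all $\sigma$. The norm of $\xi-1$ then has absolute value less than $1$, so $\xi=1$. This forces all the $x_j$ to vanish, a contradiction. After a change of sign we have $N\geq1$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:height}.

\subsection{Choice of parameters}

Let $C_0\geq20$ be a large absolute integer, to be fixed in \S\ref{ss:criterion}. Put
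\[
T=C_0mD^2b,\qquad \delta=\tfrac1{64}e^{-2T^3}.
\]
Let $N_0$ be as in Lemma~\ref{lem:unit}, and put $N_1=\lceil bN_0/\delta\rceil$. Then $T=\poly(B)$ and $N_1\leq2^{\poly(B)}$. By \eqref{eq:house}, it suffices to derive a contradiction from
\begin{equation}\label{eq:large}
\Lambda\geq(BN_1)^C,
\end{equation}
where $C$ is a sufficiently large absolute constant, chosen after $C_0$. Under \eqref{eq:large}, each term $\poly(B,N_1)$ below is at most $\Lambda/T$, and so is $\log\Lambda$. The constants in the symbols $O(\cdot)$ will not depend on $C_0$.

Define
\[
v_\sigma=\begin{cases}\lambda_\sigma&\text{if }i(\sigma)=1,\\-\lambda_\sigma&\text{if }i(\sigma)=2,\\0&\text{otherwise,}\end{cases}
\qquad \mu=\frac1D\sum_\sigma v_\sigma,\qquad y_\sigma=\frac{v_\sigma-\mu}{\Lambda}.
\]
Corollary~\ref{cor:balance} with $\nu=N_1$ gives $|\mu|\leq\delta\Lambda/N_0$. It also provides embeddings $\sigma_0,\sigma_1$ with
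\[
i(\sigma_0)=3,\qquad i(\sigma_1)=1,\qquad \lambda_{\sigma_0},\lambda_{\sigma_1}\geq\frac{\Lambda}{2mD}.
\]

Apply Lemma~\ref{lem:unit} to obtain $N$ and $\xi$. We have $|y_\sigma|\leq2$, $|Ny_{\sigma_0}|\leq\delta$ and $y_{\sigma_1}>\delta$. Therefore
\begin{equation}\label{eq:xi}
\bigl|\log|\sigma\xi|\bigr|\leq3N\quad\text{for all }\sigma,\qquad |\sigma_0\xi-1|\leq4\delta,\qquad \xi\neq1.
\end{equation}
Put $r=\lfloor\Lambda/N\rfloor$. Then for every $\sigma$,
\begin{equation}\label{eq:power}
\bigl|r\log|\sigma\xi|-v_\sigma\bigr|\leq r\delta+2N+|\mu|\leq\Lambda/N.
\end{equation}

For $1\leq\nu\leq N$, let $\varphi_\nu$ be the function given by Proposition~\ref{prop:runge} with $(i,j)=(1,2)$, and put
\[
c_\nu=\varphi_\nu(P)\,\xi^{-r\nu}\in\cO_K.
\]
Lemma~\ref{lem:estimate} shows that $\varphi_\nu(P)\neq0$ and $\log|\sigma\varphi_\nu(P)|\leq\nu v_\sigma+b\Lambda$. With \eqref{eq:power} we obtain
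\begin{equation}\label{eq:c}
c_\nu\neq0,\qquad \log\|c_\nu\|\leq(b+1)\Lambda.
\end{equation}

At $Q_3$ we have $\varphi_\nu=t^{-e_3k}\sum_{l\geq0}a_{\nu,l}t^l$. By \eqref{eq:expansion}, the numbers $a_{\nu,l}$ with $\nu\leq N$ and $l<T$ satisfy $\|a_{\nu,l}\|\leq2^{\poly(B,N)}$, and they have a common denominator of at most the same size. Put $\tau=\tau_{\sigma_0}$. Estimating the tail of the series by \eqref{eq:expansion} gives
\begin{equation}\label{eq:tail}
\begin{gathered}
\sigma_0\varphi_\nu(P)=\tau^{-e_3k}\sum_{l<T}\sigma_0(a_{\nu,l})\tau^l+\epsilon_\nu,\\
\log|\epsilon_\nu|\leq-\frac{T\Lambda}{2mD}+b\Lambda.
\end{gathered}
\end{equation}

\subsection{A vanishing criterion}\label{ss:criterion}

We shall twice meet an element $\beta\in\cO_K$ satisfying
\begin{equation}\label{eq:criterion}
\log\|\beta\|\leq O(b\Lambda),\qquad \log|\sigma_0\beta|\leq-\frac{T\Lambda}{2mD}+O(b\Lambda).
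\end{equation}
Such an element has
\[
\log|\mathrm N_{K/\Q}\beta|\leq\bigl(-C_0/2+O(1)\bigr)Db\Lambda.
\]
We fix $C_0$ so large that the right hand side is negative in both cases. Then \eqref{eq:criterion} implies $\beta=0$.

\subsection{The auxiliary polynomials}

Put $\mathbf a_\nu=(a_{\nu,l})_{l<T}\in K^T$. If $\mathbf a_\nu=0$, then $c_\nu$ satisfies \eqref{eq:criterion}, by \eqref{eq:power}, \eqref{eq:c} and \eqref{eq:tail}. This contradicts $c_\nu\neq0$. So all the $\mathbf a_\nu$ are non-zero.

For $J\subseteq\{1,\dots,N\}$, let $\rk J$ be the rank of $(\mathbf a_\nu)_{\nu\in J}$. Choose a non-empty set $I$ minimising $\rk I/\#I$, and put $\rho=\rk I$. Then
\begin{equation}\label{eq:stable}
1\leq\rho\leq T,\qquad \frac{\rho}{\#I}\leq\frac TN,\qquad \rk J\geq\rho\,\frac{\#J}{\#I}\quad\text{for all }J\subseteq I.
\end{equation}
Set
\[
M=\Bigl\lceil\frac{\Lambda}{T^2}\Bigr\rceil,\qquad L=\Bigl\lceil\frac{(\rho+\frac14)M}{\#I}\Bigr\rceil.
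\]
By \eqref{eq:large} and \eqref{eq:stable} we have $L\leq2\Lambda/(TN)$. In particular $L\leq r$ and $NL\leq\Lambda$.

For $0\leq j<L$ and $\nu\in I$, the integer $j-r\nu$ lies in $[-\Lambda,0)$. Hence for $0\leq u\leq M$,
\begin{equation}\label{eq:binom}
\left|\binom{j-r\nu}{u}\right|\leq\binom{\lfloor\Lambda\rfloor+M}{M}\leq\bigl(e(T^2+1)\bigr)^M\leq e^{\Lambda/T}.
\end{equation}

\begin{lemma}\label{lem:aux}
There are polynomials $A_\nu=\sum_{j<L}A_{\nu,j}X^j\in\cO_K[X]$ for $\nu\in I$, not all zero, with $\log\|A_{\nu,j}\|\leq O(\Lambda)$, such that each of the Laurent polynomials
\[
R_l(X)=\sum_{\nu\in I}a_{\nu,l}A_\nu(X)X^{-r\nu}\qquad(0\leq l<T)
\]
vanishes to order at least $M$ at $X=1$.
\end{lemma}

\begin{proof}
The matrix $(a_{\nu,l})_{\nu\in I,\,l<T}$ has rank $\rho$, so it is enough to impose the condition for $\rho$ suitable values of $l$. This gives the $\rho M$ equations
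\[
\sum_{\nu,j}a_{\nu,l}\binom{j-r\nu}{u}A_{\nu,j}=0\qquad(0\leq u<M).
\]
The number of unknowns is $L\cdot\#I$, which lies between $(\rho+\frac14)M$ and $\Lambda$. So the exponent in \eqref{eq:siegel} is at most $4\rho\leq4T$. After clearing denominators, the base in \eqref{eq:siegel} is $e^{O(\Lambda/T)}$, by \eqref{eq:large} and \eqref{eq:binom}.
\end{proof}

\begin{lemma}\label{lem:vanish}
The Laurent polynomial
\[
\Phi(X)=\sum_{\nu\in I}\varphi_\nu(P)A_\nu(X)X^{-r\nu}
\]
vanishes to order at least $M/2$ at $X=\xi$.
\end{lemma}

\begin{proof}
Let $0\leq u\leq M/2$, and put
\[
\beta=\frac{\xi^u\Phi^{(u)}(\xi)}{u!}=\sum_{\nu,j}c_\nu A_{\nu,j}\,\xi^j\binom{j-r\nu}{u}\in\cO_K.
\]
We verify \eqref{eq:criterion}. The first inequality follows from \eqref{eq:xi}, \eqref{eq:c}, \eqref{eq:binom}, Lemma~\ref{lem:aux} and $NL\leq\Lambda$.

For the second, regard $K$ as a subfield of $\C$ through $\sigma_0$. By \eqref{eq:tail},
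\begin{equation}\label{eq:split}
\beta=\xi^u\sum_{l<T}\tau^{l-e_3k}\frac{R_l^{(u)}(\xi)}{u!}+\sum_{\nu,j}\epsilon_\nu\,\xi^{j-r\nu}A_{\nu,j}\binom{j-r\nu}{u}.
\end{equation}
Since $v_{\sigma_0}=0$, inequalities \eqref{eq:xi} and \eqref{eq:power} give $|\xi^{j-r\nu}|\leq e^{4\Lambda}$. So the second sum in \eqref{eq:split} is at most $\exp(-T\Lambda/(2mD)+O(b\Lambda))$ in absolute value.

On the circle $|X-1|=\frac12$ we have $|X^{j-r\nu}|\leq2^\Lambda$, and hence $|R_l(X)|\leq e^{O(\Lambda)}$. By Cauchy's estimate, the $p$-th Taylor coefficient of $R_l$ at $1$ is at most $2^pe^{O(\Lambda)}$ in absolute value. It vanishes for $p<M$. For $p\geq M$ we have $p-u\geq p/2$, so
\begin{align*}
\left|\frac{R_l^{(u)}(\xi)}{u!}\right|
&\leq e^{O(\Lambda)}\sum_{p\geq M}2^p\binom pu(4\delta)^{p-u}\\
&\leq e^{O(\Lambda)}\sum_{p\geq M}(8\sqrt\delta)^p
\leq e^{-T\Lambda+O(\Lambda)}.
\end{align*}
The last step uses $8\sqrt\delta=e^{-T^3}$ and $M\geq\Lambda/T^2$. Finally $|\xi^u|\leq2^M$ and $|\tau^{l-e_3k}|\leq e^{b\Lambda}$. This proves \eqref{eq:criterion}, so $\beta=0$.
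\end{proof}

\subsection{The Wronskian}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Let $J=\{\nu\in I:A_\nu\neq0\}$. Since $L\leq r$, no two of the Laurent polynomials $A_\nu X^{-r\nu}$ with $\nu\in J$ have a monomial in common. So they form a basis of a $K$-vector space $V$, and their Wronskian $\mathcal W$ is non-zero. Taking powers of $X$ out of the rows and columns shows that $\mathcal W$ is a power of $X$ times a polynomial of degree at most $L\cdot\#J$. As $\xi\neq0,1$, we get
\begin{equation}\label{eq:upper}
\ord_1\mathcal W+\ord_\xi\mathcal W\leq L\cdot\#J\leq\rho M\frac{\#J}{\#I}+\frac M4+N.
\end{equation}

A change of basis of $V$ multiplies $\mathcal W$ by a non-zero constant, and $\mathcal W$ involves only derivatives of order less than $N$. The $R_l$ span a subspace of $V$ of dimension $\rk J$, all of whose elements vanish to order at least $M$ at $1$. By \eqref{eq:stable},
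\[
\ord_1\mathcal W\geq(M-N)\rk J\geq\rho M\frac{\#J}{\#I}-TN.
\]
The element $\Phi\in V$ is non-zero, because every $\varphi_\nu(P)$ is non-zero. So Lemma~\ref{lem:vanish} gives
\[
\ord_\xi\mathcal W\geq M/2-N.
\]
Comparing with \eqref{eq:upper}, we find $M\leq4(T+2)N$. Hence $\Lambda\leq4T^2(T+2)N$, which contradicts \eqref{eq:large}.
\end{proof}

\section{Recovering a point from its position}\label{sec:search}

In exponential time one can try every string of polynomial length. We therefore need not compute auxiliary objects of polynomial length. It is enough to know that they exist.

\begin{defn}
A procedure \emph{recovers} an algebraic number $\alpha$ \emph{at cost $A$} if there is a binary string of length at most $A$, called the \emph{advice}, on which the procedure halts within $2^A$ steps and prints a non-zero polynomial over $\Z$ vanishing at $\alpha$. Polynomials are printed as full lists of coefficients.
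\end{defn}

Finitely many procedures can be merged into one, by letting the first bits of the advice choose among them.

We use two properties of the LLL algorithm \cite[\S1]{LLL}. First, for a positive definite rational Gram matrix it finds a reduced basis $\mathbf b_1,\dots,\mathbf b_R$ in polynomial time. Second, if $\mathbf p=\sum_{j\leq j_0}p_j\mathbf b_j$ with $p_j\in\Z$ and $p_{j_0}\neq0$, then
\begin{equation}\label{eq:lll}
|\mathbf b_j|\leq2^{(R-1)/2}|\mathbf b_{j_0}^*|\leq2^{(R-1)/2}|\mathbf p|\qquad(j\leq j_0),
\end{equation}
where $\mathbf b_{j_0}^*$ is the Gram--Schmidt vector.

\begin{prop}\label{prop:recover}
There is a procedure that recovers $z_0$ at cost $\poly(B)$, for every admissible equation $(K,F)$ of size at most $B$ and every solution $P=(z_0,w_0)\in\cO_K^2$.
\end{prop}

\begin{proof}
If $\Lambda\leq\poly(B)$, then by \eqref{eq:house} the minimal polynomial of $z_0$ can serve as advice. So we may assume that $\Lambda\geq B^C$ for a large absolute constant $C$.

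\emph{A filtered space of functions.} Put $a=2mk+3$ and
\[
V=\{\varphi\in\cP_a:\ord_{Q_i}\varphi\geq-a-e_ik\text{ for all }i\}.
\]
This space is cut out by $\sum(e_i-1)a=(m-n)a$ equations. So its dimension $\rho$ is at least $na+m\geq3a$. Put $o_j=j-1-a-mk$ for $1\leq j\leq\rho$. Then
\begin{equation}\label{eq:positive}
\sum_jo_j=\rho\Bigl(\frac{\rho-1}2-a-mk\Bigr)\geq1.
\end{equation}

For each $i$, the condition $\ord_{Q_i}\varphi\geq o_j$ defines a subspace of $V$ of codimension at most $j-1$. Take bases of these subspaces as in \S\ref{ss:linear}, and choose independent vectors from them successively for $j=\rho,\dots,1$. We obtain a basis $\psi_{i,1},\dots,\psi_{i,\rho}$ of $V$, consisting of integral functions, with
\[
\ord_{Q_i}\psi_{i,j}\geq o_j,\qquad \log\|\psi_{i,j}\|\leq\poly(B).
\]
Let $M_i\in\mathrm{GL}_\rho(K)$ be the matrix taking the column $(\psi_{1,j})_j$ to the column $(\psi_{i,j})_j$. Its entries have height $\poly(B)$.

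\emph{A lattice.} Put $\ell_\sigma=\lfloor\lambda_\sigma/\log2\rfloor$. Give the $\Z$-lattice $\cO_K^\rho$ the Euclidean norm
\[
|\mathbf x|^2=\sum_\sigma\sum_j\bigl|2^{o_j\ell_\sigma}\,\sigma\bigl((M_{i(\sigma)}\mathbf x)_j\bigr)\bigr|^2.
\]
By Lemma~\ref{lem:estimate}(1), the vector $\mathbf p=(\psi_{1,j}(P))_j$ satisfies $|\mathbf p|\leq U$ for an integer $U=2^{\poly(B)}$ independent of $P$. Call a lattice vector \emph{short} if its norm is at most $2^{\rho D+4}U$.

Let $\mathbf x_1,\dots,\mathbf x_\rho$ be short. Since $|\sigma\det M_i|\geq2^{-\poly(B)}$, we have
\[
|\sigma\det(\mathbf x_1,\dots,\mathbf x_\rho)|\leq2^{\poly(B)}\,2^{-\ell_\sigma\sum_jo_j}.
\]
By \eqref{eq:positive}, the norm of this determinant is at most $2^{\poly(B)}e^{-\Lambda}<1$ in absolute value. So the determinant vanishes. Thus the short vectors span a proper $K$-subspace of $K^\rho$.

\emph{The procedure.} The advice consists of:
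\begin{itemize}
\item the multiplication table of a basis of $\cO_K$ as in \S\ref{ss:fields};
\item the polynomial $F$, the functions $\psi_{1,j}$, the matrices $M_i$ and the integer $U$;
\item rational approximations separating the embeddings $\sigma$, together with the numbers $i(\sigma)$ and $\ell_\sigma$.
\end{itemize}
By Theorem~\ref{thm:height} we have $\ell_\sigma\leq2^{\poly(B)}$, so the advice has length $\poly(B)$.

The logarithms of the eigenvalues of the Gram matrix are at most $2^{\poly(B)}$ in absolute value. Working to $2^{\poly(B)}$ bits of precision, the procedure computes a rational Gram matrix whose norm is within a factor $2$ of $|\cdot|$. It runs the LLL algorithm and keeps the basis vectors of approximate norm at most $2^{\rho D+2}U$. These are short, and by \eqref{eq:lll} their span contains $\mathbf p$.

Linear algebra over $K$ now gives a non-zero linear form vanishing on these vectors, and hence a non-zero $\varphi\in V$ with $\varphi(P)=0$. The procedure prints a non-zero integer multiple of $\mathrm N_{K/\Q}\Res_W(F,\varphi)$ with integer coefficients. Every step takes time $2^{\poly(B)}$.
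\end{proof}

\section{Application: integer points on plane curves}\label{sec:plane}

In \S\S\ref{ss:small}--\ref{ss:rational}, the polynomial $f\in\Z[X,Y]$ is absolutely irreducible, of degree $d$ and size at most $s$, and its coefficient of $Y^d$ is non-zero. Let $\cC/\Q$ be the smooth projective model and $\gamma$ its genus. The cusps are the poles of $x$.

Let $\Delta(X)$ be the discriminant of $f$ with respect to $Y$. We call an integer solution $P=(x_0,y_0)$ \emph{regular} if $\Delta(x_0)\neq0$. A regular solution is a smooth point of the plane curve, so we can view it as a point of $\cC(\Q)$.

\subsection{Small functions}\label{ss:small}

Apply Lemma~\ref{lem:eis} to $X^df(1/X,Y/X)$, divided by its leading coefficient in $Y$. It shows that each cusp $Q$ is defined over a field $K_Q$ of degree at most $d$, generated by $\poly(s)$ numbers of height $\poly(s)$.

We call a function \emph{small} if it is regular away from the cusps and has the form $U(x,y)/\Delta(x)$, where $U$ has degree and height $\poly(s)$ and is defined over a field of degree $\poly(s)$. The next lemma is a special case of Schmidt's effective Riemann--Roch theorem \cite{Sch}. We include the short proof.

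\begin{lemma}\label{lem:rr}
Let $E$ be a divisor supported on the cusps, with multiplicities of absolute value $\poly(s)$, defined over a field $K_0$ of degree $\poly(s)$. Then the Riemann--Roch space $\cL(E)$ has a basis of small functions defined over $K_0$.
\end{lemma}

\begin{proof}
Write $\varphi\in\cL(E)$ as $\sum_{j<d}u_j(x)y^j$. Both $\varphi$ and $y$ are integral over $\Qbar[x]$. So for $j,l<d$, the traces $\Tr(\varphi y^l)$ and $\Tr(y^{j+l})$ are polynomials in $x$, and their degrees are $\poly(s)$. The determinant of $(\Tr(y^{j+l}))$ is a non-zero constant multiple of $\Delta$. By Cramer's rule, each $\Delta u_j$ is a polynomial of degree $\poly(s)$.

For polynomials $U$ of these degrees, the condition $U/\Delta\in\cL(E)$ concerns only the points above $\infty$ and above the roots of $\Delta$. It consists of $\poly(s)$ linear equations, whose coefficients are among the first $\poly(s)$ Puiseux coefficients of the monomials $x^iy^j$ at those points. These have height $\poly(s)$, by Lemma~\ref{lem:eis} applied at infinity and to $f(X+\alpha,Y)$ for the roots $\alpha$ of $\Delta$. The solution space is Galois stable over $K_0$, so \S\ref{ss:linear} applies.
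\end{proof}

We record two consequences of \S\ref{ss:linear}. Let $z$ and $w$ be non-constant small functions over a field $K_0$ of degree $\poly(s)$.
\begin{enumerate}
\item[(S1)] The characteristic polynomial $\chi_z(X,Z)$ of $z$ over $K_0(x)$ lies in $K_0[X,Z]$, is monic in $Z$, and has degree and height $\poly(s)$. Hence there is a positive integer $u\leq2^{\poly(s)}$ such that $uz(P)$ is an algebraic integer for every regular solution $P$.
\item[(S2)] If $z$ and $w$ have coprime degrees, they generate the function field. The irreducible relation between them has degree and height $\poly(s)$, since its coefficients span the solution space of a linear system of that size and height. If every pole of $w$ is a pole of $z$, the relation can be taken monic in $W$.
\end{enumerate}

\subsection{Reduction to admissible equations}

We need quantitative forms of the Riemann existence theorem and of the Chevalley--Weil theorem.

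\begin{thm}[{Bilu--Strambi \cite[Theorem~1.2]{BS}}]\label{thm:BS}
Let $z\colon\cC'\to\mathbb P^1$ be a covering over $\Qbar$ of degree $m\geq2$ and genus $\gamma'$. Suppose it is unramified outside a finite set $\mathcal M$ whose elements have height at most $h_0$. Put
\[
\Xi=\bigl(2(\gamma'+1)m^2\bigr)^{10\gamma'm+12m}.
\]
Then $\Qbar(\cC')=\Qbar(z,w')$, where $F'(z,w')=0$ for an absolutely irreducible polynomial $F'$ with
\[
\deg_ZF'=\gamma'+1,\qquad \deg_WF'=m,\qquad h(F')\leq\Xi(h_0+1).
\]
The coefficients of $F'$ lie in an extension of $\Q(\mathcal M)$ of degree at most $\Xi$.
\end{thm}

\begin{thm}[{Bilu--Strambi--Surroca \cite[Theorem~1.3]{BSS}}]\label{thm:BSS}
Let $\cC'\to\cC$ be an unramified covering of smooth projective, geometrically irreducible curves, defined over a number field $K$. Suppose that $K(\cC)=K(z,w)$ and $K(\cC')=K(z,w')$, and that the two irreducible relations have degree and height at most $B$. If $P\in\cC(K)$ and $P'$ lies above $P$, then the relative discriminant $\mathfrak d$ of $K(P')/K$ satisfies
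\[
\log \mathrm N_{K/\Q}\mathfrak d\leq[K(P'):\Q]\,\poly(B).
\]
\end{thm}

\begin{prop}\label{prop:reduction}
If $\cC$ has at least three cusps, put $S=s$. Otherwise assume that $\gamma\geq1$, and put $S=2^{\gamma^3}s$. Let $P$ be a regular solution. Then there are a non-constant small function $z$ and an admissible equation $(K,F)$ of size $\poly(S)$ that has a solution in $\cO_K^2$ with first coordinate $z(P)$.
\end{prop}

\begin{proof}
\emph{At least three cusps.} Choose cusps $Q_1,Q_2,Q_3$, and let $K_0=K_{Q_1}K_{Q_2}K_{Q_3}$. By Lemma~\ref{lem:rr} there are non-constant small functions $z_i\in\cL((\gamma+1)Q_i)$ over $K_0$. The poles of $z=z_1+z_2+z_3$ are exactly $Q_1,Q_2,Q_3$. By (S1) we may rescale $z$ so that $z(P)$ is an algebraic integer.

Let $m$ be the degree of $z$. By Riemann--Roch and Lemma~\ref{lem:rr}, there is a small function $w$ over $K_0$ whose only pole is $Q_1$, of order exactly $2\gamma m+1$. Let $F$ be the monic relation given by (S2). After multiplying $w$ by a positive integer at most $2^{\poly(s)}$, we may assume that $F$ has integral coefficients. Then $w(P)$ is an algebraic integer.

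Let $K$ be generated over $K_0$ by the coefficients of one Puiseux expansion of $w$ in $1/z$ at each of the three poles. By Lemma~\ref{lem:eis} and \eqref{eq:silverman}, we have $[K:\Q]\leq d^3m^3$ and $\log|\Delta_K|\leq\poly(s)$. So $(K,F)$ is as required.

\emph{At most two cusps, $\gamma\geq1$.} Choose a cusp $Q$ and put $K_0=K_Q$. Take a non-constant small $z\in\cL((\gamma+1)Q)$ over $K_0$, rescaled so that $z(P)$ is an algebraic integer. Its degree $m_0$ is at most $\gamma+1$. As before, take a small $w$ over $K_0$ whose only pole is $Q$, of order $2\gamma m_0+1$. Let $F_0$ be the monic relation between $z$ and $w$.

By Riemann--Hurwitz, the branch locus $\mathcal M$ of $z$ has at most $4\gamma$ elements. Its finite elements are roots of the discriminant of $F_0$, so they have height $\poly(s)$. Since $\mathcal M$ is Galois stable over $K_0$, we have $[\Q(\mathcal M):\Q]\leq d\,(4\gamma)!$.

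As $\gamma\geq1$, there is a connected unramified covering $\cC'\to\cC$ of degree $3$ over $\Qbar$. The curve $\cC'$ has genus $3\gamma-2$. On it, $z$ has degree $3m_0$, branch locus $\mathcal M$, and exactly three poles. Apply Theorem~\ref{thm:BS}, in which $\Xi\leq2^{O(\gamma^3)}$. Multiply $w'$ by the leading coefficient of $F'$ with respect to $W$, and then by a suitable positive integer. We obtain a generator $w'$ whose relation $F$ is monic in $W$ and has integral coefficients. The degree and height of $F$, and the degree of its coefficient field, are $\poly(S)$.

At each pole of $z$ on $\cC'$ choose a parameter $t$ with $z=t^{-m_0}$. Let $K_1$ be generated over $K_0$ by:
\begin{itemize}
\item the coefficients of $F$;
\item the coefficients of the expansions of $w'$ at the three poles;
\item the coefficients of the expansion of $w$ at the first pole.
\end{itemize}
By Lemma~\ref{lem:eis} and \eqref{eq:silverman}, both $[K_1:\Q]$ and $\log|\Delta_{K_1}|$ are $\poly(S)$.

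Let $\mathrm{Gal}(\Qbar/K_1)$ act on $\Qbar(z,w')$, fixing $z$ and $w'$. Expansion at the first pole is injective and commutes with this action. So $w$ is fixed, that is, $w\in K_1(z,w')$. Thus the covering is defined over $K_1$.

Let $P'$ be a point above $P$, and put $K=K_1(P')$. Then $[K:K_1]\leq3$, and $\log|\Delta_K|\leq\poly(S)$ by Theorem~\ref{thm:BSS}. The equation $(K,F)$ is admissible, and $(z(P),w'(P'))\in\cO_K^2$ is a solution.
\end{proof}

\begin{cor}\label{cor:hyperbolic}
There is a procedure that, in the situation of Proposition~\ref{prop:reduction}, recovers $x_0$ at cost $\poly(S)$ for every regular solution $(x_0,y_0)$.
\end{cor}

\begin{proof}
Propositions~\ref{prop:recover} and~\ref{prop:reduction} produce a non-zero $\Theta\in\Z[Z]$ vanishing at $z(P)$. Add the polynomial $\chi=\mathrm N_{K_0/\Q}\chi_z\in\Q[X,Z]$ to the advice.

Since $z$ is non-constant, $\chi_z$ is a power of an absolutely irreducible polynomial involving $X$. So $\chi(X,\alpha)\neq0$ for every $\alpha\in\Qbar$. Hence $\Res_Z(\chi,\Theta)\in\Q[X]$ is non-zero, and it vanishes at $x_0$. The procedure clears its denominators and prints it.
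\end{proof}

\subsection{Rational curves with at most two cusps}\label{ss:rational}

\begin{prop}\label{prop:rational}
There is a procedure with the following property. If $\gamma=0$ and $\cC$ has at most two cusps, then one of the following holds.
\begin{enumerate}
\item The procedure recovers $x_0$ at cost $\poly(s)$ for every regular solution $(x_0,y_0)$.
\item There are infinitely many integer solutions, and the procedure recovers the first coordinate of one of them at cost $\poly(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that there is a regular solution $P$. Let $K$ be the field of definition of a cusp $Q_1$. It has degree at most $2$. It is contained in $K_{Q_1}$, so $\log|\Delta_K|\leq\poly(s)$.

If there is one cusp, let $t$ be a non-constant small function in $\cL(Q_1)$. If there is a second cusp $Q_2$, let $t$ be a small generator of $\cL(Q_1-Q_2)$. In both cases we take $t$ defined over $K$. The functions regular away from the cusps form the ring $K[t]$ or $K[t,t^{-1}]$, respectively. So $x=p_1(t)$ and $y=p_2(t)$, where all exponents are at most $d$ in absolute value. By \S\ref{ss:linear}, the $p_i$ have height $\poly(s)$.

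By (S1) we can choose a positive integer $u\leq2^{\poly(s)}$, independent of $P$, such that $up_1$ and $up_2$ have integral coefficients and $\alpha=ut(P)\in\cO_K$. With two cusps we can also arrange $u/t(P)\in\cO_K$. In that case $\alpha$ divides $u^2$.

\emph{One cusp.} Here $K=\Q$. Adding a multiple of $u^d$ to $t(P)$ changes $p_1$ and $p_2$ by integers. So there are infinitely many solutions, and one has $0\leq t<u^d$. Its coordinates have $\poly(s)$ digits and can serve as advice.

\emph{Two cusps, $K$ rational or imaginary quadratic.} Here $1\leq|\alpha|\leq u^2$. So $P$ itself has $\poly(s)$ digits, and (1) holds.

\emph{Two cusps, $K$ real quadratic.} Denote conjugation by a prime. It exchanges the cusps, so $tt'$ is a constant $\theta\in\Q^\times$. The point with coordinate $t_0\in K^\times$ is rational exactly when $t_0t_0'=\theta$.

There is a unit $\varepsilon>1$ of norm $1$ with $\varepsilon\equiv1\pmod{u^{d+1}}$ and
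\[
\log\varepsilon\leq2u^{2d+2}R_K\leq2^{\poly(s)}.
\]
Multiplying $t(P)$ by a power of $\varepsilon$ preserves rationality, and changes $p_1$ and $p_2$ by algebraic integers. So there are infinitely many integer solutions, and one of them has $1\leq|\alpha|<\varepsilon$.

For this solution put $\ell=\lfloor\log_2|\alpha|\rfloor\leq2^{\poly(s)}$. Consider the quadratic form
\[
\beta\longmapsto4^{-\ell}\beta^2+4^{\ell}\beta'^2
\]
on $\cO_K$. At every non-zero $\beta$ it is at least $2|\beta\beta'|\geq2$. At $\alpha$ it is at most $4+u^8$, since $|\alpha\alpha'|\leq u^4$. The procedure approximates this form by a rational one, as in Proposition~\ref{prop:recover}, and computes a reduced basis. In that basis $\alpha$ has coordinates $O(u^4)$. The advice consists of $K$, $u$, $p_1$, $\ell$ and these two coordinates. From it the procedure computes $p_1(\alpha/u)$ in time $2^{\poly(s)}$.
\end{proof}

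\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For some integer $0\leq j\leq d$, the substitution $X\mapsto X+jY$ makes the coefficient of $Y^d$ non-zero. It is a bijection on $\Z^2$, preserves genera and numbers of cusps, and increases the size polynomially. So we may assume that this coefficient is non-zero. The analogous property then holds for every irreducible factor $f_1\in\Z[X,Y]$ of $f$. By Gelfond's inequality, $f_1$ has size $\poly(s)$.

If a solution of $f_1=0$ has $x_0$ equal to a root of the discriminant of $f_1$, then $x_0$ has $\poly(s)$ digits and can serve as its own advice. This covers all integer solutions when $f_1$ is not absolutely irreducible, because a rational point then lies on all the conjugate components. Every other solution is a regular solution of an absolutely irreducible factor. It therefore falls under Corollary~\ref{cor:hyperbolic} or Proposition~\ref{prop:rational}.

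Merge these procedures into one. By the hypothesis on $g$, all the costs are bounded by a number
\[
A=\poly(2^{g^3}s),
\]
which is computable from the input. Run the merged procedure for $2^A$ steps on each binary string of length at most $A$. Whenever it prints a non-zero polynomial, find its integer roots $x_0$. For each of them find the integer roots $y_0$ of the non-zero polynomial $f(x_0,Y)$, and output the pairs $(x_0,y_0)$.

Integer roots can be found in polynomial time \cite{LLL}, so the total time is $2^{O(A)}$. Every output pair is a solution, whether or not the advice was meaningful. By Corollary~\ref{cor:hyperbolic}, the output contains every solution on a component of positive genus or with at least three cusps. By Proposition~\ref{prop:rational}, for each remaining component it contains either all solutions, or at least one of infinitely many.
\end{proof}

\end{document}
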